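\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amssymb,enumitem}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{example}{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\IP}{\mathbb P}
\newcommand{\HH}{\mathbb H}
\newcommand{\Fcal}{\mathcal F}
\newcommand{\ind}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\as}{\mathrm{a.s.}}
\newcommand{\iu}{\mathrm i}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\begin{document}

\title[Strong approximations for gradient random fields]{Strong approximations for gradient random fields and the maximum of the Ginzburg--Landau surface}
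\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a theorem of Koml\'os--Major--Tusn\'ady type for the Ginzburg--Landau $\nabla\phi$ model on $\Z^d$, $d\ge2$, with a uniformly convex potential. The gradients of this model form a stationary nonlinear field whose dependence is not summable. We couple the model with the discrete Gaussian free field so that the two surfaces differ by a stationary field which fluctuates no more than white noise, up to logarithms. Rectangular sums of gradients in a cube of side $n$ then agree almost surely to within $n^{(d-1)/2}$ times a power of $\log n$. In the plane, the heights themselves agree to within $O_{\as}(\sqrt{\log n\log\log n})$, and this rate is optimal for the class. As an application, we show that the recentred maximum of the planar model converges in law to a randomly shifted Gumbel variable, which is the free-field limit plus a constant. The proof drives both surfaces by the same noise, writes the derivative of their difference as a difference of heat kernels, and bounds it by a quenched local limit theorem with rate $t^{-1/2}$ up to logarithms.
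\end{abstract}

\maketitle

\section{Introduction}
This paper is about strong Gaussian approximation for random fields with long-range dependence. Let $\phi:\Z^d\to\R$ be the random surface with formal density $\exp\{-\sum_{x\sim y}V(\phi(x)-\phi(y))\}$, where $V$ is uniformly convex. We construct a discrete Gaussian free field $h$ on the same probability space such that $\phi-h$ is, up to an additive constant, a \emph{stationary} field. For $d=2$, with both surfaces pinned at the origin,
\[
 \max_{|x|\le n}|\phi(x)-h(x)|=O_{\as}\big(\sqrt{\log n\,\log\log n}\big),
\]
although each surface reaches heights of order $\log n$. In every dimension $d\ge2$, the increments $X_x=\phi(x+e_1)-\phi(x)$ and $Y_x=h(x+e_1)-h(x)$ satisfy
\[
 \max_{m\le n}|S_X(m)-S_Y(m)|=O_{\as}\big(n^{(d-1)/2}(\log n)^C\big),
\]
where $S_X(m)$ is the sum of $X$ over $\prod_j\{1,\dots,m_j\}$.

For $d=1$ the surface is a random walk, and the best uniform error is of order $\log n$ by the theorem of Koml\'os, Major and Tusn\'ady \cite{KMT}. Extensions of that theory cover dependent sequences \cite{BLW} and independent planar arrays \cite{Rio}. Our starting point is the recent theorem of Bonnerjee and Karmakar \cite{BK} for stationary functions of i.i.d.\ innovations on $\Z^d$. Under $p$ moments they approximate rectangular sums by white noise with error $n^{\max\{d/p,(d-1)/2\}}$ up to logarithms, and they show that dependence forces the surface term. Their theorem, like the central limit theorem of \cite{EVW}, needs summable dependence coefficients. This excludes massless fields, for which the limit is not white noise and large blocks do not become independent. Gradient fields are the basic example. We show that the surface rate survives for them.

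The weak convergence of $\phi$ to the free field is due to Naddaf and Spencer \cite{NS}; see Giacomin, Olla and Spohn \cite{GOS} for the dynamics and Miller \cite{Miller} for planar domains. The closest quantitative results are the moment generating function estimates of Conlon and Spencer \cite{CS} under a restriction on the ellipticity ratio, the homogenization of the Helffer--Sj\"ostrand equation at a small algebraic rate by Armstrong and Wu \cite{AW}, and the quantitative hydrodynamic limit of Armstrong and Dario \cite{AD}. Andres and Taylor \cite{AT} prove local limit theorems, without rates, for the associated random walk. To our knowledge, no coupling of the heights with the free field at bounded pointwise error was known in the plane.

A test of such a coupling is the maximum of the planar surface, which feels all scales. Belius and Wu \cite{BW} found its leading order, Wu and Zeitouni \cite{WZ} proved tightness along a subsequence, and Schweiger, Wu and Zeitouni \cite{SWZ} proved tightness around an explicit centering. Convergence in law, which is known for the free field \cite{BDZ}, has to our knowledge remained open. We prove it in Theorem~\ref{thm:max}, without using these three papers.

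Several ideas in the proof come from earlier work. Running two Langevin dynamics with the same noise goes back to Funaki and Spohn \cite{FS}, and their linearization is the random walk representation of \cite{HS,NS,GOS}. Closing a sensitivity estimate against a regularity estimate is a method of Gloria, Marahrens, Neukamm and Otto \cite{GNO,MO} in stochastic homogenization. Bauerschmidt and Hofstetter \cite{BH} deduced the law of the maximum of the sine-Gordon field from a different coupling with the free field. Here we apply the Gaussian Poincar\'e inequality directly to $\phi-h$. This reduces the coupling to a heat kernel estimate, which we prove with plane waves. The resulting error has such light tails at each scale that it remains negligible at the highest points of $h$.

\subsection{Organization of the paper}
Section~\ref{sec:main} describes the coupling, states the theorems and proves optimality. Sections~\ref{sec:proof} and~\ref{sec:max} prove the two theorems. The heat kernel estimates are proved in Appendices~\ref{app:llt} and~\ref{app:box}, using the lemmas of Appendix~\ref{app:aux}.

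\subsection{Notation}
For a lattice point, $|x|$ is the supremum norm; for a frequency, $|\xi|$ is the Euclidean norm. We write $m\le n$ for $m\in\{1,\dots,n\}^d$. For an edge $e=(x,x+e_i)$ put $\nabla u(e)=u(x+e_i)-u(x)$, and let $\nabla^*$ be the adjoint. A box $\Lambda$ is a product of $d$ finite integer intervals, $\ell_\Lambda(x)$ is the distance from $x$ to $\Lambda^c$, and $\Lambda_N=(0,N)^d\cap\Z^d$. We write $|f|_q$ for the $\ell^q$ norm, $\|Z\|_p$ for the $L^p(\IP)$ norm, and $\jp t=\max\{1,t\}$. Throughout, $p\ge2$ is arbitrary. The constants $C,c>0$ depend only on $d$ and $V$, and may change from line to line.

Let $(B_t(x))_{t\in\R}$, $x\in\Z^d$, be independent two-sided Brownian motions, and let $\HH=L^2(\R\times\Z^d)$. For $k\in\HH$ define $B^k$ by $dB^k_t=dB_t+k_t\,dt$. The Malliavin derivative of $F$ is $DF=(D_{s,y}F)\in\HH$. For $A\subset\R\times\Z^d$, the $\sigma$-field $\Fcal_A$ is generated by the noise $dB$ on $A$.

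\section{Strong approximation, extremes and optimality}\label{sec:main}

\subsection{The coupling and assumptions}
Let $d\ge2$. We assume throughout that
\begin{equation}\label{eq:V}
 V\in C^2(\R)\text{ is even},\qquad 0<\inf V''\le\sup V''<\infty,\qquad V''\text{ is Lipschitz}.
\end{equation}
No smallness is required. The Gibbs measure $\mu_\Lambda$ on functions vanishing outside a box $\Lambda$ has density proportional to $\exp\{-\sum_eV(\nabla\phi(e))\}$, the sum being over edges that meet $\Lambda$. By uniform convexity, the equation
\begin{equation}\label{eq:SDE}
 d\phi^\Lambda_t(x)=-\nabla^*V'(\nabla\phi^\Lambda_t)(x)\,dt+\sqrt2\,dB_t(x)\quad(x\in\Lambda),\qquad \phi_t^\Lambda=0\text{ on }\Lambda^c,
\end{equation}
has a unique stationary solution. It is the limit of the solutions started from zero at time $-T$, as $T\to\infty$. It is centered and reversible, with marginal law $\mu_\Lambda$.

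By Lemma~\ref{lem:volume}, the gradients converge as $\Lambda\uparrow\Z^d$ to a limit $\nabla\phi_t$ which does not depend on the sequence of boxes. We normalize $\phi_t(0)=0$. The limit is a translation-equivariant function of the noise, and its law is the zero-slope Gibbs state of \cite{FS}.

Given a \emph{stiffness} $\bar a>0$, let $h^\Lambda_t$ and $h_t$ be built from the potential $\bar a s^2/2$ and the \emph{same} Brownian motions. Thus $h^\Lambda_t$ is the Gaussian free field with covariance $(\bar a\nabla^*\nabla)^{-1}$ on $\Lambda$. We omit the time index when $t=0$. The fields $X$ and $Y$ are those of the introduction.

\subsection{Main theorems}
\begin{theorem}\label{thm:main}
Assume \eqref{eq:V}. There are a stiffness $\bar a>0$ and a centered stationary field $(w(x))_{x\in\Z^d}$, a translation-equivariant function of the noise, such that
\[
 \nabla\phi=\nabla h+\nabla w
\]
and the following hold for all $p\ge2$.
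\begin{enumerate}[label=\textup{(\roman*)}]
\item For every box $\Lambda$ and $x\in\Lambda$, $\ \|\phi^\Lambda(x)-h^\Lambda(x)-w(x)\|_p\le Cp^C\ell_\Lambda(x)^{-c}$.
\item If $f:\Z^d\to\R$ is supported on $n$ sites, then $\|\sum_xf(x)w(x)\|_p\le C(p+\log n)^C|f|_2$.
\item For every box $\Lambda$ and $x\in\Lambda$, $\ \|w(x)\|_p+\|\phi^\Lambda(x)-h^\Lambda(x)\|_p\le C\sqrt{p\log p}$.
\end{enumerate}
Consequently,
\begin{align}
 \max_{m\le n}|S_X(m)-S_Y(m)|&=O_{\as}\big(n^{(d-1)/2}(\log n)^C\big),\label{eq:rect}\\
 \max_{|x|\le n}|\phi(x)-h(x)|+\max_{x\in\Lambda_n}|\phi^{\Lambda_n}(x)-h^{\Lambda_n}(x)|&=O_{\as}\big(\sqrt{\log n\log\log n}\big).\label{eq:height}
\end{align}
\end{theorem}

Part (iii) and \eqref{eq:height} are informative only for $d=2$, since the heights have bounded variance when $d\ge3$. For $d=2$ put
\[
 g=\frac1{2\pi\bar a},\qquad \beta_c=\frac2{\sqrt g},\qquad m_N=2\sqrt g\log N-\frac34\sqrt g\log\log N.
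\]
By \cite{BDZ,BL}, there is a random variable $\mathcal Z\in(0,\infty)$ such that $\max h^{\Lambda_N}-m_N$ converges in law to a variable $M_\infty$ with $\IP(M_\infty\le u)=\E\exp(-\mathcal Ze^{-\beta_cu})$.

\begin{theorem}\label{thm:max}
Let $d=2$ and assume \eqref{eq:V}. There is a constant $c_V\in\R$ such that
\[
 \lim_{N\to\infty}\mu_{\Lambda_N}\Big(\max_{x\in\Lambda_N}\phi(x)\le m_N+c_V+u\Big)=\E\exp\big(-\mathcal Ze^{-\beta_cu}\big),\qquad u\in\R.
\]
\end{theorem}

Thus the limit law depends on the potential through two numbers only, $\bar a$ and $c_V$.

\subsection{Examples}
\begin{example}[Potentials]
Condition \eqref{eq:V} holds for the dipole gas potential $V(s)=s^2/2-z\cos s$ with $|z|<1$, and for $V(s)=s^2/2+z\log\cosh s$ with any $z\ge0$.
\end{example}

\begin{example}[Smooth averages]
Let $f\in C_c^\infty(\R^d)$. Summation by parts and Theorem~\ref{thm:main}(ii) give
\[
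 \Big\|n^{-d/2}\sum_xf(x/n)(X_x-Y_x)\Big\|_p\le C_f\,(p+\log n)^C\,n^{-1}.
\]
This is the Naddaf--Spencer theorem with a rate. The limiting variance is proportional to $\int\xi_1^2|\xi|^{-2}|\hat f(\xi)|^2d\xi$, which is not a multiple of $\int f^2$. Hence the covariances of $X$ are not absolutely summable. So $X$ is a Bernoulli shift, with the paths $B(x)$ as innovations, for which the dependence measure $\Delta_2$ of \cite{BK} is infinite.
\end{example}

\subsection{Optimality of the planar rate}
We do not claim that the exponent $(d-1)/2$ in \eqref{eq:rect} is necessary for this model. The rate in \eqref{eq:height} is sharp, including the iterated logarithm.

\begin{proposition}\label{prop:sharp}
Let $d=2$. Let $V$ satisfy \eqref{eq:V} with $\frac12\le V''\le1$, $V''=\frac12$ on $[-2,2]$ and $V''=1$ outside $[-3,3]$. For any couplings of $\phi\sim\mu_{\Lambda_N}$ with a free field $h$ on $\Lambda_N$ of any fixed stiffness,
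\[
 \IP\Big(\max_{\Lambda_N}|\phi-h|\ge c\sqrt{\log N\log\log N}\Big)\longrightarrow1.
\]
\end{proposition}

\begin{proof}
If the stiffness differs from $\bar a$, the two maxima differ by order $\log N$, by Theorem~\ref{thm:max}. So suppose it equals $\bar a$.

We first show $\bar a\le3/4$. The Brascamp--Lieb inequality \cite{BrL} gives $\Var\nabla\phi(e)\le2$, so $\E V''(\nabla\phi(e))\le3/4$ by Chebyshev's inequality. The Cram\'er--Rao inequality gives
$\Cov(\phi)\succeq(\nabla^*\E[V''(\nabla\phi)]\nabla)^{-1}\succeq\frac43(\nabla^*\nabla)^{-1}$.
The Green function at the centre of $\Lambda_N$ diverges, so Theorem~\ref{thm:main}(iii) forces $1/\bar a\ge4/3$.

Let $r=\lceil(\log N)^{1/4}\rceil$. Place $M=N^{2-o(1)}$ squares of radius $r$ in $\Lambda_N$, at mutual distance at least $2$. Let $\psi_i$ be the Dirichlet Green function of the $i$th square with pole at its centre, and put
\[
 v=|\nabla\psi_i|_2^2\asymp\log r,\qquad F_i(u)=\sum_e\nabla\psi_i(e)\nabla u(e).
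\]
Then $F_i(u)$ is the value of $u$ at the centre minus an average over the boundary. Hence $|F_i(\phi)-F_i(h)|\le2\max|\phi-h|$. The $F_i(h)$ are independent $N(0,v/\bar a)$ variables, so $\max_iF_i(h)=(1+o_\IP(1))\sqrt{2v\log M/\bar a}$.

The function $V(s)-s^2/2$ is Lipschitz, and $|\nabla\psi_i|_1\le Cr\sqrt v$. The change of variables $\phi\mapsto\phi+s\psi_i$ therefore gives $\E e^{sF_i(\phi)}\le\exp(s^2v/2+Csr\sqrt v)$ for $s>0$. Since $r=o(\sqrt{\log M})$, a union bound gives $\max_iF_i(\phi)\le(1+o_\IP(1))\sqrt{2v\log M}$. The claim follows from $\bar a\le3/4$.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}
The proof of Theorem~\ref{thm:main} has four steps.
\begin{itemize}
\item \textbf{Linearization} (\S\ref{ssc:lin}): the derivative of $\phi^\Lambda(x)-h^\Lambda(x)$ with respect to the noise is the difference between a random and a deterministic heat kernel.
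\item \textbf{A local limit theorem} (\S\ref{ssc:llt}): on $\Z^d$, the relative size of this difference at time $t$ is about $t^{-1/2}$.
\item \textbf{From the lattice to a box} (\S\ref{ssc:box}): a boundary at distance $\ell$ changes the difference by a negative power of $\ell$.
\item \textbf{Aggregation} (\S\ref{ssc:agg}): we integrate these bounds over time.
\end{itemize}

\subsection{Linearization}\label{ssc:lin}
An \emph{environment} is a measurable family of conductances $b_t(e)$ with values in a fixed compact subinterval of $(0,\infty)$. For $s\le t$, let $P^b_{t,s}$ be the propagator of $\partial_tu=-\nabla^*b_t\nabla u$ on $\Z^d$. The row $P^b_{t,s}(x,\cdot)$ is the law at time $s$ of a walk that starts from $x$ at time $t$ and runs backward in time with jump rates $b$. The transposed kernel is a propagator for the time-reversed environment.

We use the Nash--Aronson estimates \cite[Appendix B]{GOS}. There is $\alpha\in(0,1)$ such that, with $\tau=t-s$ and $\Gamma_\tau(x)=C\jp\tau^{-d/2}\exp(-c|x|/\jp\tau^{1/2})$, every environment satisfies
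\begin{align}
 P^b_{t,s}(x,y)&\le\Gamma_\tau(x-y),\label{eq:N1}\\
 |P^b_{t,s}(x,y)-P^b_{t,s}(x',y)|&\le\Big(\frac{|x-x'|}{\jp\tau^{1/2}}\Big)^\alpha\big\{\Gamma_\tau(x-y)+\Gamma_\tau(x'-y)\big\}.\label{eq:N2}
\end{align}
The form \eqref{eq:N2} follows by applying Nash's H\"older estimate for bounded solutions on the second half of $[s,t]$, and taking a geometric mean with \eqref{eq:N1}. By \eqref{eq:N1} and the strong Markov property,
\begin{equation}\label{eq:exit}
 \text{the walk moves farther than $K\jp\tau^{1/2}$ within time $\tau$ with probability at most $Ce^{-cK}$.}
\end{equation}

Let $P^{b,\Lambda}_{t,s}\le P^b_{t,s}$ be the kernel killed outside a box $\Lambda$. Odd reflection in the boundary hyperplanes extends a Dirichlet solution to a bounded solution on $\Z^d$ for the reflected environment. We extend $P^{b,\Lambda}_{t,s}(x,y)$ in $x$ in this way. Applying \eqref{eq:N2} to the extension gives
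\begin{equation}\label{eq:N3}
 |P^{b,\Lambda}_{t,s}(x,\cdot)-P^{b,\Lambda}_{t,s}(x',\cdot)|_1\le C\Big(\frac{|x-x'|}{\jp\tau^{1/2}}\Big)^\alpha,\qquad
 |P^{b,\Lambda}_{t,s}(x,\cdot)|_1\le C\Big(\frac{\ell_\Lambda(x)}{\jp\tau^{1/2}}\Big)^\alpha\quad(x\in\Lambda).
\end{equation}
The second bound is the first with $x'$ on the boundary. If $K$ is a signed sum of boundedly many rows of such kernels with the same $\tau$, then by \eqref{eq:N1},
\begin{equation}\label{eq:N4}
 |K|_2^2\le C\jp\tau^{-d/2}|K|_1\le C\jp\tau^{-d/2}.
\end{equation}

We also use two facts from Gaussian analysis. The first is the Maurey--Pisier inequality \cite{Pisier}, applied conditionally on $\Fcal_A$: for $F$ in the Sobolev space $\mathbb D^{1,p}$,
\begin{equation}\label{eq:P}
 \|F-\E[F\mid\Fcal_A]\|_p\le C\sqrt p\,\big\|\,|\ind_{A^c}DF|_\HH\big\|_p.
\end{equation}
The second is Rademacher's theorem on Wiener space \cite{ES}. If $L$ is a bounded random variable and, for each $k\in\HH$, $|F(B^k)-F(B)|\le L|k|_\HH$ almost surely, then $F\in\mathbb D^{1,p}$ and $|DF|_\HH\le L$.

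Subtracting two copies of \eqref{eq:SDE} gives
\begin{equation}\label{eq:shift}
 \phi^\Lambda_t(B^k)-\phi^\Lambda_t(B)=\sqrt2\int_{-\infty}^tP^{b,\Lambda}_{t,s}k_s\,ds,
\end{equation}
where $b_t(e)$ is the average of $V''$ between the two gradients. Put $a^\Lambda_t=V''(\nabla\phi^\Lambda_t)$ and $a_t=V''(\nabla\phi_t)$. Write $P^\Lambda=P^{a^\Lambda,\Lambda}$ and $P=P^a$, and write $\bar P^\Lambda_t$, $\bar P_t$ for the kernels with constant conductance $\bar a$. Letting $k\to0$ in \eqref{eq:shift} gives $D_{s,y}\phi^\Lambda_t(x)=\sqrt2P^\Lambda_{t,s}(x,y)\ind_{\{s<t\}}$. Hence $w^\Lambda:=\phi^\Lambda-h^\Lambda$ satisfies
\begin{equation}\label{eq:Dw}
 D_{-t,y}\,w^\Lambda(x)=\sqrt2\,R^\Lambda_t(x,y),\qquad R^\Lambda_t:=P^\Lambda_{0,-t}-\bar P^\Lambda_t,\quad t>0.
\end{equation}
For $d=2$, the bound \eqref{eq:N4} just fails to be integrable in $t$. The next step supplies the missing decay.

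\subsection{A local limit theorem}\label{ssc:llt}
Put $R_t=P_{0,-t}-\bar P_t$ and $\eps_t=(p+\log\jp t)^C\jp t^{-1/2}$.

\begin{theorem}\label{thm:llt}
There is $\bar a>0$ such that, for all $t>0$ and $p\ge2$,
\[
 \sum_y\|R_t(0,y)\|_p\le C\eps_t,\qquad \sup_y\|R_t(0,y)\|_p\le C\jp t^{-d/2}\eps_t.
\]
\end{theorem}

This fixes the stiffness. For a random family $K=(K_t(y))$, write
\[
 [K]_{S,p}=\Big\|\Big(\int_S^\infty|K_t|_2^2\,dt\Big)^{1/2}\Big\|_p.
\]
Minkowski's inequality and Theorem~\ref{thm:llt} give
\begin{equation}\label{eq:tailR}
 [R(x,\cdot)]_{S,p}\le C\Big(\int_S^\infty\jp t^{-d/2}\eps_t^2\,dt\Big)^{1/2}\le Cp^C\jp S^{-c},\qquad S\ge0.
\end{equation}

\subsection{From the lattice to a box}\label{ssc:box}
\begin{theorem}\label{thm:box}
For every box $\Lambda$ and $x\in\Lambda$, $\ [R^\Lambda(x,\cdot)-R(x,\cdot)]_{0,p}\le Cp^C\ell_\Lambda(x)^{-c}$.
\end{theorem}

It follows that, uniformly up to the boundary,
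\begin{equation}\label{eq:tailRL}
 [R^\Lambda(x,\cdot)]_{S,p}\le Cp^C\jp S^{-c}.
\end{equation}
Indeed, for $S\le\ell_\Lambda(x)^4$ we combine Theorem~\ref{thm:box} with \eqref{eq:tailR}. For $S>\ell_\Lambda(x)^4$, the bounds \eqref{eq:N3} and \eqref{eq:N4} give $\int_S^\infty|R^\Lambda_t(x,\cdot)|_2^2\,dt\le CS^{-\alpha/4}$.

\subsection{Aggregation}\label{ssc:agg}
\subsubsection*{Step 1: construction of $w$.}
The variables $w^\Lambda(x)$ are centered. By \eqref{eq:Dw}, Theorem~\ref{thm:box} and \eqref{eq:P} with $A=\emptyset$, they are Cauchy in $\mathbb D^{1,p}$ as $\ell_\Lambda(x)\to\infty$. The limit $w(x)$ has $D_{-t,y}w(x)=\sqrt2R_t(x,y)$, and it satisfies (i). It does not depend on the sequence of boxes, so it is translation-equivariant. Passing to the limit in $\nabla\phi^\Lambda=\nabla h^\Lambda+\nabla w^\Lambda$ gives $\nabla\phi=\nabla h+\nabla w$.

\subsubsection*{Step 2: moments.}
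Let $r_t(y)=\|R_t(0,y)\|_p$. By \eqref{eq:P}, Minkowski's inequality and stationarity,
\[
 \Big\|\sum_xf(x)w(x)\Big\|_p^2\le Cp\int_0^\infty\big||f|*r_t\big|_2^2\,dt.
\]
For $t\le n$ the integrand is at most $|f|_2^2|r_t|_1^2\le C|f|_2^2\eps_t^2$. For $t>n$ it is at most $|f|_1^2|r_t|_2^2\le Cn|f|_2^2\,t^{-1}\eps_t^2$. Integration gives (ii).

For (iii), use \eqref{eq:N4} on $[0,S]$ and \eqref{eq:tailR}, \eqref{eq:tailRL} on $(S,\infty)$. For $S\ge2$ this gives
\[
 \|w(x)\|_p+\|w^\Lambda(x)\|_p\le C\sqrt p\,\big(\sqrt{\log S}+p^CS^{-c}\big).
\]
Take $S$ to be a sufficiently large fixed power of $p$.

\subsubsection*{Step 3: almost sure bounds.}
We have $\phi(x)-h(x)=w(x)-w(0)$. Also $S_X(m)-S_Y(m)=\sum_xf(x)w(x)$, where $f=\pm1$ on two faces with at most $n^{d-1}$ sites each, and $f=0$ elsewhere. Apply $\IP(|Z|>e\|Z\|_p)\le e^{-p}$ with $p=(d+2)\log n$. A union bound over $O(n^d)$ indices and the Borel--Cantelli lemma give \eqref{eq:rect} and \eqref{eq:height}. \qed

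\section{Proof of the limit law for the maximum}\label{sec:max}
Let $d=2$ and $\Lambda=\Lambda_N$. In this section we abbreviate $\phi=\phi^\Lambda$ and $h=h^\Lambda$. Fix $\beta>\beta_c$, and let $T_N(K)=\{x\in\Lambda:h(x)\ge m_N-K\}$. We use the following results on the free field, rescaled to stiffness $\bar a$.
\begin{enumerate}[label=\textup{(G\arabic*)}]
\item The variables $\max h-m_N$ and $Z_N=\sum_{x\in\Lambda}e^{\beta(h(x)-m_N)}$ are tight \cite{BDZ}, \cite[Section 2]{BL}.
\item For each $K$, the probability that two points of $T_N(K)$ lie at a distance in $[r,N/r]$ tends to $0$ as $N\to\infty$ and then $r\to\infty$ \cite[Theorem 1.1]{DZ}.
\item Call $x$ a \emph{peak} if it maximizes $h$ within distance $N^{1/3}$. The point process of the pairs $\big(h(x)-m_N,(h(x)-h(x+z))_{z\in\Z^2}\big)$, with $x$ a peak, converges in law to a process $\{(t_i,\sigma_i)\}$. Given $\mathcal Z$, the limit is Poisson with intensity $\mathcal Z\beta_ce^{-\beta_ct}dt\otimes\nu$, where $\nu$ is a deterministic probability measure on $[0,\infty)^{\Z^2}$. The convergence is vague in $t$, with the product topology for $\sigma$ \cite[Theorem 2.1]{BL}.
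\end{enumerate}
Since $\Var h(x)\le g\log N+C$, each site belongs to $T_N(K)$ with probability at most $N^{-2+o(1)}$. Therefore
\begin{equation}\label{eq:bulk}
 \IP\big(\ell_\Lambda(x)\le2\sqrt N\text{ for some }x\in T_N(K)\big)\longrightarrow0.
\end{equation}

\subsection{Perturbations seen from the high points}
Write $\E_j$ for conditional expectation given the noise on $[-2^j,0]\times\Z^2$. Call a family $(U(x))_{x\in\Lambda}$ \emph{admissible} if, uniformly in $x$ and $N$, for all $j\ge1$ and $p\ge2$,
\begin{equation}\label{eq:adm}
 \|U(x)-\E_jU(x)\|_p\le Cp^C2^{-cj},\qquad \|\E_jU(x)\|_p\le C\sqrt{pj}.
\end{equation}
Call it \emph{$J$-small} if, in addition, $\|U(x)\|_p\le Cp^C2^{-cJ}$. Every admissible family is $1$-small.

Both $w^\Lambda$ and $w$ are admissible. The first bound in \eqref{eq:adm} follows from \eqref{eq:P}, \eqref{eq:tailR} and \eqref{eq:tailRL}. The second follows from \eqref{eq:P}, since $|D\E_jU(x)|_\HH^2\le Cj$ for these families by \eqref{eq:N4}.

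\begin{lemma}\label{lem:high}
For each $K>0$ there is an event $\Omega_K$ with $\IP(\Omega_K^c)\le3\IP(Z_N>K)$ such that every $J$-small family satisfies
\[
 \E\Big[\ind_{\Omega_K}\sum_{x\in\Lambda}e^{\beta(h(x)-m_N)}\big(e^{2\beta|U(x)|}-1\big)\Big]\le CK2^{-cJ}.
\]
\end{lemma}

\begin{proof}
Put $g_j=\E_jh$ and $Z_{N,j}=\sum_xe^{\beta(h(x)-g_j(x)-m_N)}$. The field $h-g_j$ is measurable with respect to the $\sigma$-field $\mathcal G_j$ of the noise before time $-2^j$. The field $g_j$ is centered Gaussian and independent of $\mathcal G_j$, with variances at most $Cj$.

By Jensen's inequality, $Z_N/Z_{N,j}\ge\exp(\beta\sum_x\pi(x)g_j(x))$ for some $\mathcal G_j$-measurable probability weights $\pi$. Hence $\IP(Z_N\ge Z_{N,j}\mid\mathcal G_j)\ge1/2$. The $\mathcal G_j$ decrease in $j$. Decompose according to the largest $j\le j_0$ with $Z_{N,j}>K$, and let $j_0\to\infty$. This gives $\IP(\sup_jZ_{N,j}>K)\le2\IP(Z_N>K)$. Set $\Omega_K=\{Z_N\le K,\ \sup_jZ_{N,j}\le K\}$.

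Write $U=\sum_{j\ge J}U_j$, where $U_J=\E_JU$ and $U_j=\E_jU-\E_{j-1}U$ for $j>J$. For some $c_1\in(0,1)$ we have $\|U_j(x)\|_p\le C\min\{p^C2^{-2c_1j},\sqrt{pj}\}$. Let $\lambda_j=1/(j(j+1))$, so that $\sum_{j\ge1}\lambda_j=1$. By convexity,
\[
 e^{2\beta|U|}-1\le\sum_{j\ge J}\lambda_j\big(e^{2\beta|U_j|/\lambda_j}-1\big)\le C2^{-c_1J}+\sum_{j\ge J}H_j,\qquad H_j=e^{2\beta|U_j|/\lambda_j}\ind_{\{|U_j|>2^{-c_1j}\}}.
\]
Markov's inequality, with $p$ a small power of $2^j$, gives $\IP(|U_j(x)|>2^{-c_1j})\le C\exp(-2^{cj})$. H\"older's inequality and the sub-Gaussian bounds on $g_j$ and $U_j$ then give
\[
 \E\big[e^{\beta g_j(x)}H_j(x)\big]\le C\exp(Cj^5-c2^{cj})\le C2^{-j}.
\]
The pair $(g_j,H_j)$ is independent of $\mathcal G_j$. Therefore
\[
 \E\Big[\ind_{\{Z_{N,j}\le K\}}\sum_xe^{\beta(h(x)-m_N)}H_j(x)\Big]\le CK2^{-j}.
\]
Summing over $j\ge J$ proves the lemma.
\end{proof}

We record two consequences, both uniform in $N$.
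\begin{enumerate}[label=(\alph*)]
\item If $U$ is admissible, then $\max(h+U)-m_N$ is tight. The maximum is attained in $T_N(K)$ with probability tending to $1$ as $K\to\infty$.
\item For fixed $K$ and $J$-small $U$, we have $\max_{T_N(K)}|U|\to0$ in probability as $J\to\infty$.
\end{enumerate}
Claim (b) follows from the lemma, (G1) and Markov's inequality. For (a), the lemma with $J=1$ shows that $\max(h-m_N+2|U|)$ is bounded above in probability. This bounds $\max(h+U)-m_N$ from above. It also bounds $|U|$ at the maximizer of $h$, which gives the lower bound. Finally, at a maximizer of $h+U$, the quantity $h-m_N=2(h+U-m_N)-(h+2U-m_N)$ is bounded below in probability.

\subsection{Replacing the error by an independent field}
Fix $J$ and put $S=2^J$. Let $h^*=h^\Lambda_{-S}$, which is a free field on $\Lambda$. Define a probability vector $q$ by $q(y)=\bar P_S(0,y)$ for $0<|y|\le S$, with the remaining mass at $0$. With $A_x=[-S,0]\times\{y:|y-x|\le S\}$, put
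\begin{gather*}
 w_S(x)=\E[w(x)\mid\Fcal_{A_x}],\qquad \zeta(x)=w_S(x)+\sqrt2\int_{-S}^0\sum_{|y-x|\le S}\bar P_{-s}(x,y)\,dB_s(y),\\
 \tilde\phi(x)=\sum_yq(y)h^*(x+y)+\zeta(x),\qquad x\in\Lambda^\circ:=\{x:\ell_\Lambda(x)>\sqrt N\}.
\end{gather*}
The field $\zeta$ is stationary and $2S$-dependent, has sub-Gaussian marginals, and does not depend on $N$. It is independent of $h^*$.

Let $U=(\phi-\tilde\phi)\ind_{\Lambda^\circ}$. We claim that $U$ is $J$-small for $N\ge S^2$, with constants independent of $J$. On $\Lambda^\circ$ we have $U=(w^\Lambda-w)+(w-w_S)+G$, where, with $h^*$ extended by odd reflection,
\begin{align*}
 G(x)={}&\sum_{|y|>S}\bar P_S(0,y)\{h^*(x+y)-h^*(x)\}\\
 &+\sqrt2\int_{-S}^0\sum_y\big\{\bar P^\Lambda_{-s}(x,y)-\bar P_{-s}(x,y)\ind_{\{|y-x|\le S\}}\big\}\,dB_s(y).
\end{align*}
The first summand is $J$-small by Theorem~\ref{thm:main}(i). The second is admissible, because $\E_j$ commutes with conditioning on $\Fcal_{A_x}$. It is $J$-small by \eqref{eq:P}, \eqref{eq:tailR} and \eqref{eq:N1}. For the third, \eqref{eq:exit}--\eqref{eq:N4} give $|D_{-t,\cdot}G(x)|_2^2\le Ce^{-c\sqrt S}\jp t^{-1-\alpha/2}$, and \eqref{eq:P} applies. This proves the claim.

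Put $\tilde M_N=\max_{\Lambda^\circ}\tilde\phi-m_N$. Apply (a) to $w^\Lambda$ and to $w^\Lambda-U$, apply (b) to $U$, and use \eqref{eq:bulk}. We find that $\max\phi-m_N$ and $\tilde M_N$ are tight, and that
\begin{equation}\label{eq:close}
 \lim_{J\to\infty}\limsup_{N\to\infty}\IP\big(|\max\phi-m_N-\tilde M_N|>\delta\big)=0\qquad\text{for every }\delta>0.
\end{equation}

\subsection{Passage to the limit}
Keep $J$ fixed. Peaks and the sets $T_N(K)$ now refer to $h^*$. Write $\bar h(x)=\sum_yq(y)h^*(x+y)$. By independence and Jensen's inequality,
\[
 \E\Big[\sum_{x\in\Lambda^\circ}e^{\beta(\bar h(x)-m_N+2|\zeta(x)|)}\,\Big|\,h^*\Big]\le C_J\sum_{x\in\Lambda}e^{\beta(h^*(x)-m_N)}.
\]
The right side is tight. As in the proof of (a), $\bar h-m_N$ is therefore bounded below in probability at the maximizer of $\tilde\phi$. So, with high probability for large $K$, this maximizer is within distance $S$ of some $y\in T_N(K)$. Outside the event in (G2), the highest point of $h^*$ within distance $r$ of $y$ is a peak once $N$ is large. Define
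\[
 M_N^{K,r}=\max\{\tilde\phi(x+z)-m_N:\ x\in T_N(K)\text{ a peak},\ |z|\le r,\ x+z\in\Lambda^\circ\}.
\]
We have shown that $\IP(M_N^{K,r}\ne\tilde M_N)\to0$ when $N$, $r$ and $K$ tend to infinity in this order.

Distinct peaks are at distance at least $N^{1/3}$. Given $h^*$, the restrictions of $\zeta$ to their $r$-neighbourhoods are thus i.i.d.\ for large $N$. By (G1), (G3) and \eqref{eq:bulk}, $M_N^{K,r}$ converges in law to
\[
 \max_{i:\,t_i\ge-K}(t_i+\Theta_i^r),\qquad \Theta_i^r=\max_{|z|\le r}\Big\{\zeta_i(z)-\sum_yq(y)\sigma_i(z+y)\Big\},
\]
where the $\zeta_i$ are independent copies of $\zeta$. As $r,K\to\infty$, these maxima increase to $M=\sup_i(t_i+\Theta_i^\infty)$. Hence $\tilde M_N$ converges in law to $M$, and $M$ is finite by tightness. The marks $\Theta_i^\infty$ are i.i.d.\ and independent of $(t_i)$, so
\[
 \IP(M\le u)=\E\exp\big(-\mathcal Ze^{-\beta_cu}\,\E e^{\beta_c\Theta_1^\infty}\big).
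\]
Thus $M$ has the law of $M_\infty+c_J$, where $c_J=\beta_c^{-1}\log\E e^{\beta_c\Theta_1^\infty}$ is finite.

By \eqref{eq:close}, every subsequential limit law of the tight sequence $\max\phi-m_N$ is the weak limit of the laws of $M_\infty+c_J$ as $J\to\infty$. Hence $c_J$ converges to some $c_V\in\R$, and $\max\phi-m_N$ converges in law to $M_\infty+c_V$. This proves Theorem~\ref{thm:max}. \qed

\section*{AI usage statement}
This paper was written by an AI system. Its proofs have not been independently refereed.

\begin{thebibliography}{99}\small
\bibitem{AT} S.~Andres and P.~A. Taylor, Local limit theorems for the random conductance model and applications to the Ginzburg--Landau $\nabla\phi$ interface model, \emph{J. Stat. Phys.} 182 (2021).
\bibitem{AD} S.~Armstrong and P.~Dario, Quantitative hydrodynamic limits of the Langevin dynamics for gradient interface models, \emph{Electron. J. Probab.} 29 (2024).
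\bibitem{AW} S.~Armstrong and W.~Wu, $C^2$ regularity of the surface tension for the $\nabla\phi$ interface model, \emph{Comm. Pure Appl. Math.} 75 (2022).
\bibitem{BH} R.~Bauerschmidt and M.~Hofstetter, Maximum and coupling of the sine-Gordon field, \emph{Ann. Probab.} 50 (2022).
\bibitem{BW} D.~Belius and W.~Wu, Maximum of the Ginzburg--Landau fields, \emph{Ann. Probab.} 48 (2020).
\bibitem{BLW} I.~Berkes, W.~Liu and W.~B. Wu, Koml\'os--Major--Tusn\'ady approximation under dependence, \emph{Ann. Probab.} 42 (2014).
\bibitem{BL} M.~Biskup and O.~Louidor, Full extremal process, cluster law and freezing for the two-dimensional discrete Gaussian free field, \emph{Adv. Math.} 330 (2018).
\bibitem{BK} S.~Bonnerjee and S.~Karmakar, Strong approximations for dependent random fields, arXiv:2610.38202 (2026).
\bibitem{BDZ} M.~Bramson, J.~Ding and O.~Zeitouni, Convergence in law of the maximum of the two-dimensional discrete Gaussian free field, \emph{Comm. Pure Appl. Math.} 69 (2016).
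\bibitem{BrL} H.~J. Brascamp and E.~H. Lieb, On extensions of the Brunn--Minkowski and Pr\'ekopa--Leindler theorems, including inequalities for log concave functions, and with an application to the diffusion equation, \emph{J. Funct. Anal.} 22 (1976).
\bibitem{CS} J.~G. Conlon and T.~Spencer, A strong central limit theorem for a class of random surfaces, \emph{Comm. Math. Phys.} 325 (2014).
\bibitem{DZ} J.~Ding and O.~Zeitouni, Extreme values for two-dimensional discrete Gaussian free field, \emph{Ann. Probab.} 42 (2014).
\bibitem{EVW} M.~El Machkouri, D.~Voln\'y and W.~B. Wu, A central limit theorem for stationary random fields, \emph{Stochastic Process. Appl.} 123 (2013).
\bibitem{ES} O.~Enchev and D.~W. Stroock, Rademacher's theorem for Wiener functionals, \emph{Ann. Probab.} 21 (1993).
\bibitem{FS} T.~Funaki and H.~Spohn, Motion by mean curvature from the Ginzburg--Landau $\nabla\phi$ interface model, \emph{Comm. Math. Phys.} 185 (1997).
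\bibitem{GOS} G.~Giacomin, S.~Olla and H.~Spohn, Equilibrium fluctuations for $\nabla\varphi$ interface model, \emph{Ann. Probab.} 29 (2001).
\bibitem{GNO} A.~Gloria, S.~Neukamm and F.~Otto, Quantification of ergodicity in stochastic homogenization: optimal bounds via spectral gap on Glauber dynamics, \emph{Invent. Math.} 199 (2015).
\bibitem{HS} B.~Helffer and J.~Sj\"ostrand, On the correlation for Kac-like models in the convex case, \emph{J. Stat. Phys.} 74 (1994).
\bibitem{KMT} J.~Koml\'os, P.~Major and G.~Tusn\'ady, An approximation of partial sums of independent RV's, and the sample DF, I and II, \emph{Z. Wahrsch. Verw. Gebiete} 32 (1975) and 34 (1976).
\bibitem{MO} D.~Marahrens and F.~Otto, Annealed estimates on the Green function, \emph{Probab. Theory Related Fields} 163 (2015).
\bibitem{Miller} J.~Miller, Fluctuations for the Ginzburg--Landau $\nabla\phi$ interface model on a bounded domain, \emph{Comm. Math. Phys.} 308 (2011).
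\bibitem{NS} A.~Naddaf and T.~Spencer, On homogenization and scaling limit of some gradient perturbations of a massless free field, \emph{Comm. Math. Phys.} 183 (1997).
\bibitem{Pisier} G.~Pisier, Probabilistic methods in the geometry of Banach spaces, in \emph{Lecture Notes in Math.} 1206, Springer, 1986.
\bibitem{Rio} E.~Rio, Strong approximation for set-indexed partial sum processes via KMT constructions III, \emph{ESAIM Probab. Stat.} 1 (1997).
\bibitem{SWZ} F.~Schweiger, W.~Wu and O.~Zeitouni, Tightness of the maximum of Ginzburg--Landau fields, arXiv preprint (2024).
\bibitem{WZ} W.~Wu and O.~Zeitouni, Subsequential tightness of the maximum of two dimensional Ginzburg--Landau fields, \emph{Electron. Commun. Probab.} 24 (2019).
\end{thebibliography}

\appendix
\section*{Organization of the appendix}
Appendix~\ref{app:llt} proves Theorem~\ref{thm:llt}, and Appendix~\ref{app:box} deduces Theorem~\ref{thm:box} from it. Both use the four lemmas of Appendix~\ref{app:aux}, which depend only on \S\ref{ssc:lin}.

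\section{Proof of Theorem \ref{thm:llt}}\label{app:llt}
By Lemma~\ref{lem:volume}, the law of $a$ is invariant under space-time translations, lattice symmetries and time reversal. For $\xi\in[-\pi,\pi]^d$ let
\[
 e_\xi(x)=e^{\iu\xi\cdot x},\qquad u_t=u_t^\xi=P_{t,0}e_\xi,\qquad \chi_t(\xi)=\E u_t(0).
\]
Then $|u_t|\le1$. The field $u_t/e_\xi$ is stationary in space, jointly with $a$, so $\E u_t=\chi_t(\xi)e_\xi$. We estimate first the fluctuations of $u_t$, then its mean, and then the kernel.

\subsection{Fluctuations of plane waves}
We claim that
\begin{equation}\label{eq:wave}
 \|u_t(0)-\chi_t(\xi)\|_p\le C(p+\log\jp t)^C|\xi|.
\end{equation}
Fix $T\ge2$. By increasing $p$, we may assume $p\ge\log T$. Define the finite numbers
\[
 A=\sup_{0\le t\le T}\|u_t(0)-\chi_t(\xi)\|_p,\qquad M=\sup_{0\le t\le T}\sup_e\|\nabla u_t(e)\|_p.
\]

\emph{Gradients control fluctuations.} Fix $t\le T$, let $F=u_t(0)$, and take the cylinders $Q_{j,n}$ of Lemma~\ref{lem:pert}. Since $V''$ is Lipschitz, Lemma~\ref{lem:resp} gives $|a(B^k)-a(B)|_{L^2(Q_{j,n})}\le C2^j|k|_\HH$. Hence, by \eqref{eq:pert},
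\[
 |F(B^k)-F(B)|\le L|k|_\HH,\qquad L=C\sum_{j,n}2^{j(1-d/2)}e^{-c|n|}\sup_{Q_{j,n}}|\nabla u|.
\]
Here $u$ is the solution for the unshifted noise, and $L$ is bounded.

The equation gives $|\partial_s\nabla u_s(e)|\le C\sum_{e'}|\nabla u_s(e')|$, the sum being over edges that meet $e$. So the supremum of $|\nabla u(e)|$ over a subinterval of $[0,T]$ of length at most $1$ has $L^p$ norm at most $CM$. Each $Q_{j,n}$ is covered by $CT^{1+d/2}$ pairs consisting of an edge and such an interval. Since $T^{1/p}\le e$, we get $\|\sup_{Q_{j,n}}|\nabla u|\|_p\le CM$. There are at most $Cp$ values of $j$, and $d\ge2$, so $\|L\|_p\le CpM$. By \eqref{eq:P},
\begin{equation}\label{eq:AM}
 A\le Cp^{3/2}M.
\end{equation}

\emph{Fluctuations control gradients.} Let $\tau\ge1$. If $0\le t-s\le\tau$, then \eqref{eq:N1} gives $|P_{t,s}e_\xi-e_\xi|\le C\sqrt\tau|\xi|$, and so $|\nabla P_{t,s}e_\xi|\le C\sqrt\tau|\xi|$. This bounds $\nabla u_t$ for $t\le\tau$. For $t>\tau$, write
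\[
 u_t=P_{t,t-\tau}(u_{t-\tau}-\E u_{t-\tau})+\chi_{t-\tau}(\xi)P_{t,t-\tau}e_\xi.
\]
Apply the deterministic bound \eqref{eq:N2} and Minkowski's inequality to the first term. We obtain
\[
 M\le C\tau^{-\alpha/2}A+C\sqrt\tau|\xi|.
\]
Insert this in \eqref{eq:AM} with $\tau=C'p^{3/\alpha}$, where $C'$ is large enough that the term in $A$ is absorbed. Then $A\le Cp^C|\xi|$, which proves \eqref{eq:wave}.

\subsection{The mean of a plane wave}
Let $v=u_s-\E u_s$. Translating $y$ to the origin gives
\[
 \chi_{t+s}-\chi_t\chi_s=\E\sum_yP_{t+s,s}(0,y)v(y)=\E\Big[v(0)\sum_xP_{t+s,s}(x,0)e^{-\iu\xi\cdot x}\Big].
\]
By time reversal, the last sum has the law of $\overline{u_t(0)}$. Since $\E v(0)=0$, the Cauchy--Schwarz inequality and \eqref{eq:wave} give
\begin{equation}\label{eq:mult}
 |\chi_{t+s}(\xi)-\chi_t(\xi)\chi_s(\xi)|\le C|\xi|^2\log^C(2+t+s).
\end{equation}
Lattice symmetry and \eqref{eq:N1} give
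\[
 \chi_t(\xi)=1-\sigma(t)|\xi|^2+O(\jp t^2|\xi|^4),\qquad \sigma(t)=\tfrac12\sum_yy_1^2\,\E P_{t,0}(0,y).
\]
Letting $\xi\to0$ in \eqref{eq:mult} yields $|\sigma(t+s)-\sigma(t)-\sigma(s)|\le C\log^C(2+t+s)$. Therefore $\lim_j2^{-j}\sigma(2^jt)$ exists and differs from $\sigma(t)$ by at most $C\log^C(2+t)$. This limit is additive and nonnegative, so it equals $\bar at$ for a constant $\bar a$. The bound $P_{t,0}\le Ct^{-d/2}$ forces $\sigma(t)\ge ct$ for large $t$, so $\bar a>0$.

The symbol of $\bar P_t$ is $e^{-t\theta(\xi)}$, with $\theta(\xi)=2\bar a\sum_i(1-\cos\xi_i)$. For $t\ge2$ let $n=\lceil\sqrt t\,\rceil$ and $s=t/n$. The expansion above gives $|\chi_s-e^{-s\theta}|\le C(|\xi|^2\log^Ct+t|\xi|^4)$, and \eqref{eq:mult} gives $|\chi_t-\chi_s^n|\le Cn|\xi|^2\log^Ct$. Since $|\chi_s^n-e^{-t\theta}|\le n|\chi_s-e^{-s\theta}|$, these bounds and \eqref{eq:wave} imply
\begin{equation}\label{eq:symbol}
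 \|u_t^\xi(0)-e^{-t\theta(\xi)}\|_p\le C\eps_t(1+t|\xi|^2)^2,\qquad t\ge2.
\end{equation}

\subsection{From plane waves to the kernel}
For a random kernel $K$ put $\tn K=\sum_y\sup_x\|K(x,x+y)\|_p$. This norm is invariant under transposition. If $|K'(x,y)|\le\gamma(x-y)$ with $\gamma$ deterministic, then $\tn{KK'}$ and $\tn{K'K}$ are at most $|\gamma|_1\tn K$.

Fix $t\ge2$. Let $R=P_{t,0}-\bar P_t$ and $R'=P_{2t,t}-\bar P_t$. Both have the law of $R_t$, and so does the transpose of $R$. For $\delta\in(0,1]$,
\[
 (R\bar P_{\delta t})(0,y)=\frac1{(2\pi)^d}\int_{[-\pi,\pi]^d}\big(u_t^\xi(0)-e^{-t\theta(\xi)}\big)e^{-\delta t\theta(\xi)}e^{-\iu\xi\cdot y}\,d\xi.
\]
By \eqref{eq:symbol}, this has $L^p$ norm at most $C_\delta t^{-d/2}\eps_t$. Use this bound for $|y|\le C\sqrt t\log t$ and \eqref{eq:N1} for larger $y$. After increasing the exponent in $\eps_t$, we get
\begin{equation}\label{eq:smooth}
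 \tn{\bar P_{\delta t}R}=\tn{R\bar P_{\delta t}}\le C_\delta\eps_t.
\end{equation}

Now decompose
\[
 P_{2t,0}-\bar P_{2t}=R'\bar P_t+\bar P_tR+(R'\bar P_{\delta t})R+R'(I-\bar P_{\delta t})R.
\]
By \eqref{eq:smooth} and \eqref{eq:N1}, the first three terms have norm at most $C_\delta\eps_t$. By \eqref{eq:N2}, the kernel $(I-\bar P_{\delta t})R$ has a deterministic majorant $\gamma$ with
\[
 |\gamma|_1\le C\sum_z\bar P_{\delta t}(0,z)(|z|/\sqrt t)^\alpha\le C\delta^{\alpha/2}.
\]
Fix $\delta$ so that this is at most $1/2$. Then $\tn{R_{2t}}\le\frac12\tn{R_t}+C\eps_t$ for $t\ge2$. Also $\tn{R_t}\le C$ for all $t$, by \eqref{eq:N1}. Since $\frac12<2^{-1/2}$, iteration gives $\tn{R_t}\le C\eps_t$.

Finally, $P_{2t,0}-\bar P_{2t}=R'P_{t,0}+\bar P_tR$, and both $P_{t,0}$ and $\bar P_t$ are bounded by $C\jp t^{-d/2}$. This gives the pointwise bound. \qed

\section{Proof of Theorem \ref{thm:box}}\label{app:box}
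Let $\ell=\ell_\Lambda(x)$. Unless stated otherwise, kernels are evaluated in the row $x$, and walks start from $x$ at time $0$. For a small constant $\kappa>0$, to be fixed below, put
\[
 \eta=\alpha\kappa/4,\qquad \rho=\ell^{1-\kappa},\qquad T_0=\ell^{2-\eta},\qquad T_1=\ell^{2+\eta}.
\]
By \eqref{eq:tailR}, $[R]_{T_0,p}\le Cp^C\ell^{-c}$. By \eqref{eq:N3} and \eqref{eq:N4}, $[R^\Lambda]_{T_1,p}\le C\ell^{-c}$. In view of \eqref{eq:N4}, it remains to show that
\begin{equation}\label{eq:goal}
 \int_0^{T_0}|R^\Lambda_t-R_t|_1\frac{dt}{\jp t}\qquad\text{and}\qquad\int_{T_0}^{T_1}|R^\Lambda_t|_1\frac{dt}t
\end{equation}
have $L^p$ norms at most $Cp^C\ell^{-c}$. This is trivial for bounded $\ell$, so let $\ell$ be large.

\subsection{Comparison of the environments}
Let $O=\{z:\ell_\Lambda(z)>\rho,\ |z-x|\le\ell^2\}$. Let $\tilde a$ equal $a^\Lambda$ on the edges meeting $O$ during $[-T_1,0]$, and equal $a$ otherwise. Apply Lemma~\ref{lem:volume} with moment $p+\log\ell$ to the polynomially many edges and unit time intervals involved. This gives $c_0\in(0,1/4)$, independent of $\kappa\le1/2$, such that $\|\sup|\tilde a-a|\|_p\log\ell\le C\sqrt p\,\ell^{-c_0}$. By \eqref{eq:pert2},
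\begin{equation}\label{eq:tilde}
 \Big\|\sup_{-T_1\le s\le t\le0}\ \sup_z|P^{\tilde a}_{t,s}(z,\cdot)-P_{t,s}(z,\cdot)|_1\Big\|_p\le C\sqrt p\,\ell^{-c_0}.
\end{equation}
Fix $\kappa=c_0/8$. The walks in $a^\Lambda$ and $\tilde a$ can be coupled to agree until they leave $O$ or time $T_1$ has elapsed.

\subsection{Short times}
For $t\le T_0$, \eqref{eq:exit} shows that a walk in any environment leaves $O$ with probability at most $C\exp(-\ell^c)$. Hence
\[
 |P^\Lambda_{0,-t}-P^{\tilde a}_{0,-t}|_1+|\bar P^\Lambda_t-\bar P_t|_1\le C\exp(-\ell^c).
\]
Together with \eqref{eq:tilde}, this bounds the first integral in \eqref{eq:goal}.

\subsection{Times at which the boundary is felt}
Let $t\in[T_0,T_1]$, $n=\lceil\ell^{4\kappa}\rceil$ and $s=t/n$. Then $\ell\le s\le\rho^2\ell^{-\kappa}$. Put $\Lambda'=\{z:\ell_\Lambda(z)>2\rho\}$. For an environment $b$, let $K^b_t(y)$ be the probability that the walk lies in $\Lambda'$ at the times $-s,-2s,\dots,-ns$ and ends at $y$.

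By \eqref{eq:exit}, outside an event of probability $C\exp(-\ell^c)$, the walk moves less than $\rho/2$ during each of the $n$ steps. If it also lies in $\Lambda'$ at the $n$ sampling times, then it never leaves $O$. Let $\tau$ and $\tau'$ be the elapsed times at which the walk exits $\Lambda$ and $\Lambda'$, and let $\mathsf P^b$ be its law. It follows that
\begin{equation}\label{eq:skel}
 |K_t^{a^\Lambda}-K_t^{\tilde a}|_1\le C\exp(-\ell^c),\qquad
 |P^{b,\Lambda}_{0,-t}-K^b_t|_1\le\mathsf P^b(\tau'\le t<\tau)+C\exp(-\ell^c).
\end{equation}
At time $\tau'$ the walk is within distance $2\rho$ of $\Lambda^c$. The strong Markov property and \eqref{eq:N3} give, for every $b$,
\begin{equation}\label{eq:layer}
 \int_{T_0}^{T_1}\mathsf P^b(\tau'\le t<\tau)\frac{dt}t\le\frac C{T_0}\int_0^{T_1}\Big(\frac\rho{\sqrt u}\Big)^\alpha du\le C\ell^{2\eta-\alpha\kappa}=C\ell^{-\alpha\kappa/2}.
\end{equation}
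Next, $K_t^b$ is a product of $n$ sub-Markov kernels. Telescope the difference of two such products, keeping the constant-conductance factors first:
\[
 |K_t^{\tilde a}-K_t^{\bar a}|_1\le\sum_{i=0}^{n-1}\sum_z\bar P_{is}(x,z)\,\big|P^{\tilde a}_{-is,-(i+1)s}(z,\cdot)-\bar P_s(z,\cdot)\big|_1.
\]
By \eqref{eq:tilde}, Theorem~\ref{thm:llt} and stationarity, the $L^p$ norm of the right side is at most
\[
 Cn(\sqrt p\,\ell^{-c_0}+\eps_s)\le Cp^C\ell^{-c_0/2}.
\]
Combine this with \eqref{eq:skel} and \eqref{eq:layer} for $b=a^\Lambda$ and $b=\bar a$. This bounds the second integral in \eqref{eq:goal}. \qed

\section{Auxiliary results and their proofs}\label{app:aux}
A \emph{cylinder of size $r\ge1$} centred at $x_0$ is a set $Q=[t_0,t_1]\times\{e:\operatorname{dist}(e,x_0)\le r\}$ with $t_1-t_0\le r^2$.

\subsection{Deterministic estimates}
\begin{lemma}\label{lem:energy}
If $u$ is a bounded solution of $\partial_tu=-\nabla^*b\nabla u$ on $[t_0,t_1]\times\Z^d$, then
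\[
 |\nabla u|^2_{L^2(Q)}\le C\sum_xe^{-|x-x_0|/r}|u_{t_0}(x)|^2.
\]
\end{lemma}

\begin{proof}
We may take $u$ real. Let $\omega(x)=e^{-|x-x_0|/r}$, and denote by a bar the average over the two endpoints of an edge. Then $|\nabla\omega|\le C\bar\omega/r$, and
\[
 \frac12\frac d{dt}\sum_x\omega u^2=-\sum_eb\,\bar\omega(\nabla u)^2-\sum_eb\,\bar u\,\nabla\omega\,\nabla u\le-c\sum_e\bar\omega(\nabla u)^2+\frac C{r^2}\sum_x\omega u^2.
\]
Apply Gronwall's inequality.
\end{proof}

\begin{lemma}\label{lem:pert}
Fix $t>0$. Let $I_0=[t-1,t]\cap[0,t]$ and $I_j=[t-4^j,t-4^{j-1}]\cap[0,t]$ for $j\ge1$. At most $C\log(2+t)$ of these intervals are nonempty. Let $Q_{j,n}$ be the cylinder of size $2^j$ over $I_j$ centred at $2^jn$, for $n\in\Z^d$. For environments $b,b'$, bounded $f$ and $u_s=P^b_{s,0}f$,
\begin{equation}\label{eq:pert}
 |P^{b'}_{t,0}f(0)-P^b_{t,0}f(0)|\le C\sum_{j,n}2^{-jd/2}e^{-c|n|}\,|(b'-b)\nabla u|_{L^2(Q_{j,n})}.
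\end{equation}
In particular,
\begin{equation}\label{eq:pert2}
 \sup_x|P^{b'}_{t,0}(x,\cdot)-P^b_{t,0}(x,\cdot)|_1\le C\log(2+t)\sup|b'-b|.
\end{equation}
\end{lemma}

\begin{proof}
Let $v_s=P^{b'}_{t,s}(0,\cdot)$. Differentiating $\sum_xv_s(x)u_s(x)$ in $s$ gives
\[
 P^b_{t,0}f(0)-P^{b'}_{t,0}f(0)=\int_0^t\sum_e\nabla v_s\,(b'_s-b_s)\,\nabla u_s\,ds.
\]
Lemma~\ref{lem:energy} in reversed time and \eqref{eq:N1} give $|\nabla v|_{L^2(Q_{j,n})}\le C2^{-jd/2}e^{-c|n|}$. The Cauchy--Schwarz inequality on each cylinder proves \eqref{eq:pert}. Lemma~\ref{lem:energy} also gives $|\nabla u|_{L^2(Q_{j,n})}\le C2^{jd/2}|f|_\infty$, and \eqref{eq:pert2} follows by duality and translation.
\end{proof}

\subsection{Estimates for the dynamics}
\begin{lemma}\label{lem:volume}
Let $\Lambda\subset\Lambda'$ be boxes, and let $e$ be an edge with an endpoint $x$ such that $\ell=\ell_\Lambda(x)\ge4$. For every time interval $I$ of length $1$,
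\[
 \Big\|\sup_{t\in I}|\nabla\phi^\Lambda_t(e)-\nabla\phi^{\Lambda'}_t(e)|\Big\|_p\le C\sqrt p\,\ell^{-c}.
\]
Hence $\nabla\phi_t=\lim_{\Lambda\uparrow\Z^d}\nabla\phi_t^\Lambda$ exists, and the bound also holds with $\phi$ in place of $\phi^{\Lambda'}$.
\end{lemma}

\begin{proof}
By \eqref{eq:P}, \eqref{eq:N3} and \eqref{eq:N4}, for every box and all sites $y,y'$ in or adjacent to it,
\begin{equation}\label{eq:incr}
 \|\phi_t^\Lambda(y)-\phi_t^\Lambda(y')\|_p\le C\sqrt{p\log(2+|y-y'|)}.
\end{equation}
On $\Lambda$, the difference $z=\phi^\Lambda-\phi^{\Lambda'}$ solves $\partial_tz=-\nabla^*b\nabla z$ for some environment $b$. In particular, $\|\partial_tz_t(y)\|_p\le C\sqrt p$ for $y\in\Lambda$.

On $[-\ell,0]$ put $\tilde z=(z-z_{-\ell}(x))\ind_\Lambda$ and $f=(\partial_t+\nabla^*b\nabla)\tilde z$. Then $f$ is supported on the endpoints of edges leaving $\Lambda$, and $\|f_t(y)\|_p\le C\sqrt p\,(\ell+|y-x|)$. Duhamel's formula gives
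\[
 \tilde z_0=P^b_{0,-\ell}\tilde z_{-\ell}+\int_{-\ell}^0P^b_{0,s}f_s\,ds.
\]
Apply \eqref{eq:N2} and \eqref{eq:incr} to the first term, and \eqref{eq:N1} to the second. For $\ell\ge2$ this yields
\[
 \|\nabla z_0(e)\|_p\le C\sqrt p\,\big(\ell^{-\alpha/2}\sqrt{\log\ell}+e^{-c\sqrt\ell}\big).
\]
By stationarity, the same bound holds at every time. The bound on the supremum follows because $|\partial_t\nabla z(e)|\le C\sum_{e'}|\nabla z(e')|$, the sum being over edges that meet $e$.
\end{proof}

\begin{lemma}\label{lem:resp}
For each $k\in\HH$ and each cylinder $Q$ of size $r$, almost surely,
\[
 |\nabla\phi(B^k)-\nabla\phi(B)|_{L^2(Q)}\le Cr|k|_\HH.
\]
\end{lemma}

\begin{proof}
The laws of $B$ and $B^k$ are equivalent. By Lemma~\ref{lem:volume}, it therefore suffices to prove the bound for $\phi^\Lambda$, uniformly over boxes containing the edges of $Q$. Split the right side of \eqref{eq:shift} as $z'+z''$, where $z'$ comes from $k\ind_{\{s\ge t_0-r^2\}}$ and $z''$ from the rest.

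For $t\le t_1$ we have $|z'_t|_2\le Cr|k|_\HH$, because the propagator contracts $\ell^2$. The energy identity then gives
\[
 \int_{t_0-r^2}^{t_1}|\nabla z'_t|_2^2\,dt\le C\int_{t_0-r^2}^{t_1}|z'_t|_2|k_t|_2\,dt\le Cr^2|k|_\HH^2.
\]
The odd extension of $z''$ is a bounded solution of the homogeneous equation on $[t_0,t_1]\times\Z^d$. By \eqref{eq:N3}, \eqref{eq:N4} and $d\ge2$,
\[
 |z''_{t_0}(x)-z''_{t_0}(x_0)|^2\le C|k|_\HH^2\int_{r^2}^\infty\tau^{-d/2}\Big(\frac{|x-x_0|}{\sqrt\tau}\Big)^\alpha d\tau\le C|k|_\HH^2\,r^{2-d}\Big(\frac{|x-x_0|}r\Big)^\alpha.
\]
Lemma~\ref{lem:energy}, applied to $z''-z''_{t_0}(x_0)$, gives $|\nabla z''|^2_{L^2(Q)}\le Cr^2|k|_\HH^2$.
\end{proof}

\end{document}
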